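\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\spp}{\mathfrak{sp}}
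\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Taut}{Taut}

\begin{document}

\title{Compact quotients in corank one and fibrations of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/H$ be a reductive homogeneous space of real corank one, with $G$ not necessarily simple and $H$ not necessarily symmetric. We prove that a compact quotient $\Gamma\backslash G/H$, with $\Gamma$ not virtually cyclic, forces a flag variety of $G$ to fiber over the boundary of $\Gamma$. From this we classify the spaces of corank one that admit compact quotients, apart from those modelled on the real pseudo-Riemannian hyperbolic spaces. Thus, in corank one, Kobayashi's conjecture on standard quotients is equivalent to his space form conjecture, and it holds whenever $G$ has real rank at most two. We also prove in corank one the conjecture that compact quotients imply local geometric fibrations, and show that its converse fails.
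\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem and main theorem}

Let $G$ be a connected real linear reductive Lie group and $H$ a reductive subgroup. A \emph{compact quotient} of $G/H$ is the quotient by a discrete subgroup $\Gamma\subset G$ that acts properly and cocompactly. If a reductive subgroup $L\subset G$ acts properly and cocompactly, then so do its uniform lattices, and the resulting quotients are called \emph{standard}.\footnote{In \cite{KMT}, $L$ is required to be transitive. We only require cocompactness, a condition that does not see the compact factors of $H$.} The existence problem is governed by the following conjecture (see \cite{KY} and \cite[Conj.\,1.2]{KMT}).

\begin{conj}[Kobayashi]\label{conj:Kob}
A reductive homogeneous space with a compact quotient has a standard compact quotient.
\end{conj}

Let $K$ and $K_H=K\cap H$ be maximal compact subgroups of $G$ and $H$. Then $G/H$ is a vector bundle $N$ over $K/K_H$, of rank
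\[
d=d(G/H)=\dim G/K-\dim H/K_H .
\]
Kassel, Morita and Tholozan \cite{KMT} showed that the sphere bundle of $N$ is fiber-homotopically trivial when a compact quotient exists, and ruled out many families in this way. Their obstruction has to be computed one family at a time. This is practicable for symmetric spaces, but not for arbitrary reductive subgroups, which come from arbitrary representations.

Here we treat all spaces of \emph{corank one} at once, that is, all $G/H$ with $\rk_\R G-\rk_\R H=1$. Choose Cartan subspaces $\ab_H\subset\ab$ of $H$ and $G$, so that $\ab_H=\omega^\perp$ for some $\omega\in\ab$. The ray $\R_+\omega$ defines a point of the visual boundary of $G/K$. Its $G$-orbit is a flag variety $F_\omega$. Our main theorem is as follows.

\begin{thm}\label{thm:main}
Let $G/H$ have corank one and $d\geq2$, and let $\Gamma\subset G$ be a torsion-free discrete subgroup acting properly and cocompactly on $G/H$. Then $\Gamma$ is word hyperbolic and, for a suitable sign of $\omega$, there is a $\Gamma$-equivariant locally trivial fibration
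\[
F_\omega\longrightarrow\partial\Gamma
\]
whose fibers are translates of a closed union of Bruhat cells of codimension $d-1$. The mod~$2$ Poincar\'e polynomial of $F_\omega$ is divisible by $1+t^{d-1}$.
\end{thm}

The hyperbolicity of $\Gamma$ is due to Kassel and Tholozan \cite{KT}. The new point is that the fibers fill all of $F_\omega$, whatever $H$ is.

\subsection{Root systems and applications}

The divisibility in Theorem~\ref{thm:main} bounds $d$ in terms of the root system of $G$, and the proof of the theorem determines the root multiplicities of $H$. Together, these facts leave very few possibilities. We state the outcome using the following notion, where $W$ is the restricted Weyl group.

\begin{defn}
Let $G'/H'$ be a reductive homogeneous space with $G'$ simple. We say that $G'/H'$ is a \emph{model} of $G/H$ if $d(G/H)=d(G'/H')$ and $\g'$ can be identified with a simple ideal of $\g$ in such a way that $W\ab_H$ is the preimage of $W'\ab_{H'}$ under the projection $\ab\to\ab'$.
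\end{defn}

A space has compact quotients exactly when its model does, and it inherits standard ones from its model (Lemma~\ref{lem:model}). As in \cite{KMT}, put $\nu(q)=\lfloor q/2\rfloor$ if $q\equiv0,6,7 \bmod 8$, and $\nu(q)=\lfloor q/2\rfloor+1$ otherwise.

\begin{thm}\label{thm:class}
Let $G/H$ be a reductive homogeneous space of corank one that admits a compact quotient. Then either a reductive normal subgroup of $G$ of real rank one acts properly and cocompactly on $G/H$, or $G/H$ has a model in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{c|c|c|c|c}
 & $G'$ & $H'$ & Conditions & $L$\\ \hline
\textup{(1)} & $\SO_0(p,q+1)$ & $\SO_0(p,q)$ & $p\geq4$, $q\geq1$, $2^{\nu(q)}\mid p$ & see below\\
\textup{(2)} & $\SU(2k,2)$ & $\U(2k,1)$ & $k\geq1$ & $\Sp(k,1)$\\
\textup{(3)} & $\SO_0(2k,2)$ & $\U(k,1)$ & $k\geq2$ & $\SO_0(2k,1)$\\
\textup{(4)} & $\SU(2k,2)$ & $\Sp(k,1)$ & $k\geq1$ & $\U(2k,1)$\\
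\textup{(5)} & $\SO_0(4,3)$ & $G_{2(2)}$ & --- & $\SO_0(4,1)$\\
\textup{(6)} & $\SO(8,\C)$ & $\SO(7,\C)$ & --- & $\Spin(7,1)$
\end{tabular}
\end{center}
\end{thm}

In rows (2)--(6), the subgroup $L$ provides standard quotients; see \cite{KY}. Row (1) consists of the double covers of the pseudo-Riemannian hyperbolic spaces $\Hyp^{p,q}_\R$. These have standard quotients for $q=1$, $q=3$ and $(p,q)=(8,7)$. Kobayashi's \emph{space form conjecture} is Conjecture~\ref{conj:Kob} for the spaces $\Hyp^{p,q}_\R$. We therefore obtain:

\begin{coro}\label{cor:equiv}
Conjecture~\ref{conj:Kob} holds for all reductive homogeneous spaces of corank one if and only if the space form conjecture holds.
\end{coro}

We do not settle the space form conjecture, and we prove nothing new in corank at least two.

\subsection{Some important special cases}

\subsubsection{Groups of small rank}
In corank zero only finite groups act properly \cite{Kob89}, and if $H$ is compact one can take $L=G$. In real rank two, row (1) contains only the standard case $q=1$. Hence:

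\begin{coro}
Conjecture~\ref{conj:Kob} holds for every reductive homogeneous space of a reductive group of real rank at most two.
\end{coro}

\subsubsection{Complex and exceptional groups}
Row (1) can only occur if $\g$ has a simple ideal $\so(p,q+1)$.

\begin{coro}
Let $G/H$ have corank one. If $\g$ has no simple ideal $\so(p,n)$ with $p\geq n\geq3$, then Conjecture~\ref{conj:Kob} holds for $G/H$. If $G$ is simple of real rank at least two, and is either exceptional or a complex group not of type $D_4$, then $G/H$ has no compact quotient.
\end{coro}

For instance, $\SO(7,\C)/G_2(\C)$ and $G_{2(2)}/\SU(2,1)$ have no compact quotients. In both cases $N$ is trivial, so the obstruction of \cite{KMT} vanishes.

\subsection{Local geometric fibrations}

A \emph{local geometric fibration} of $G/H$ is a smooth fibration of an open subset by translates of $K/K_H$. One exists if and only if the tangential homogeneous space of Kobayashi and Yoshino has a compact quotient \cite[Prop.\,9.3]{KMT}. Conjecture~1.14 of \cite{KMT}, which goes back to Kobayashi and Yoshino, asserts that this is equivalent to the existence of a compact quotient of $G/H$. We decide both implications in corank one.

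\begin{thm}\label{thm:local}
\begin{enumerate}[label={\upshape(\arabic*)}]
\item A reductive homogeneous space of corank one with a compact quotient has local geometric fibrations. In particular, $N$ is trivial as a vector bundle.
\item The space $G_{2(2)}/\SU(2,1)$ has local geometric fibrations but no compact quotient.
\end{enumerate}
\end{thm}

\subsection{Earlier work}

Kassel \cite{Kas} described the Cartan projections of groups acting properly in corank one. Kassel and Tholozan \cite{KT} proved that the cocompact ones are Anosov, and excluded several families by bounding the dimension of $\partial\Gamma$. This is the closest precedent for our argument. What we add is a lower bound for $d$, valid for every reductive $H$, which always meets the topological upper bound.

The fibers in Theorem~\ref{thm:main} are balanced thickenings in the sense of Kapovich, Leeb and Porti \cite{KLPa}, whose work extends that of Guichard and Wienhard \cite{GW}. Their relation to the hyperplanes $W\omega^\perp$ is studied by Davalo and Riestenberg \cite{DR}. In this language, the theorem says that a certain domain of discontinuity is empty. The homology of thickenings was used by Dumas and Sanders \cite{DS}, and fibrations arising from extremal dimension bounds appear in the work of Canary and Tsouvkas \cite{CT}. See also \cite{Li} for a topological obstruction to Anosov representations into orthogonal groups.

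For the symmetric spaces that survive our reduction we rely on \cite{KMT}. The complex and quaternionic pseudo-Riemannian hyperbolic spaces require an argument with Pontryagin classes. That result and the idea of its proof are announced in \cite[\S\,7]{KMT}, and we include a proof.

\subsection{Structure of the paper}

Section~\ref{s:rem} collects the results we quote. Theorem~\ref{thm:main} is proved in Section~\ref{s:fib}. In Section~\ref{s:roots} we derive a short list of possible models, and in Section~\ref{s:elim} we eliminate the superfluous ones, which proves Theorem~\ref{thm:class}. Theorem~\ref{thm:local} is proved in Section~\ref{s:local}.

\section{Reminders: proper actions and flag varieties}\label{s:rem}

\subsection{Proper and cocompact actions}

We may assume that $H$ is connected and stable under a Cartan involution $\theta$ of $G$. Write $\g=\kk\oplus\p$, and fix a $G$-invariant and $\theta$-invariant symmetric form $B$ on $\g$ such that $\langle X,X'\rangle=-B(X,\theta X')$ is a scalar product. Let $\q=\h^\perp$. Let $\ab_H$ be maximal abelian in $\p\cap\h$, and let $\ab\supset\ab_H$ be maximal abelian in $\p$. We identify $\ab$ with $\ab^*$. The restricted root spaces are denoted by $\g_\alpha$, and $m_\alpha=\dim\g_\alpha$.

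A closed Weyl chamber $\ab^+$ determines a set $\Delta$ of simple roots, a minimal parabolic subgroup $P$, and the Cartan projection $\mu\colon G\to\ab^+$. We have $\|\mu(gg')-\mu(g)\|\leq\|\mu(g')\|$ and $\mu(g^{-1})=\iota\mu(g)$, where $\iota=-w_0$ is the opposition involution.

\begin{fact}[\cite{Ben,Kob96,Kob89}]\label{fact:proper}
\begin{enumerate}[label={\upshape(\arabic*)}]
\item A closed subgroup of $G$ acts properly on $G/H$ if and only if $g\mapsto\dist(\mu(g),W\ab_H)$ is a proper function on it.
\item A torsion-free discrete subgroup $\Gamma$ that acts properly has $\cd\Gamma\leq d$, with equality if and only if it acts cocompactly.
\item A reductive subgroup $L$ that acts properly acts cocompactly if and only if its Riemannian symmetric space has dimension $d$.
\end{enumerate}
\end{fact}

A group acting properly and cocompactly is finitely generated. By Selberg's lemma we may therefore assume that it is torsion-free, and we may pass between locally isomorphic linear simple groups.

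\begin{lem}\label{lem:model}
Let $G'/H'$ be a model of $G/H$. Then $G/H$ has a compact quotient if and only if $G'/H'$ has one. If $G'/H'$ has a standard compact quotient, then so does $G/H$.
\end{lem}

\begin{proof}
The distance from $\mu(g)$ to $W\ab_H$ equals the corresponding distance for the image of $g$ in the adjoint group of $\g'$. So a torsion-free discrete group acting properly on $G/H$ projects isomorphically onto a discrete group acting properly on the model. In the other direction, regard $\g'$ as an ideal of $\g$. A subgroup acting properly on the model then gives one acting properly on $G/H$. In both directions cocompactness is preserved, by Fact~\ref{fact:proper}(2)--(3).
\end{proof}

\begin{fact}[{Kassel--Tholozan \cite{KT}}]\label{fact:sharp}
If $\Gamma$ is discrete and acts properly and cocompactly on $G/H$, then there are $c,c'>0$ such that $\dist(\mu(\gamma),W\ab_H)\geq c|\gamma|-c'$ for all $\gamma\in\Gamma$, where $|\gamma|$ is the word length.
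\end{fact}

\subsection{Flag varieties and Anosov subgroups}

We regard a nonzero $\lambda\in\ab$ also as a point of the visual boundary of $G/K$, and write $F_\lambda$ for its $G$-orbit. It is a closed connected manifold of dimension $\sum_{\alpha>0,\,\alpha(\lambda)\neq0}m_\alpha$. The Tits angle $\angle$ is a $G$-invariant, lower semicontinuous distance on the visual boundary. On directions of $\ab$ it is the Euclidean angle.

\begin{fact}[{Kapovich--Leeb--Porti \cite{KLPb}}]\label{fact:anosov}
Let $\mu_0\in\ab^+$ be nonzero and fixed by $\iota$, and let $\Gamma\subset G$ be finitely generated. Suppose that there are $c,c'>0$ with $\alpha(\mu(\gamma))\geq c|\gamma|-c'$ for all $\gamma\in\Gamma$ and all $\alpha\in\Delta$ such that $\alpha(\mu_0)>0$. Then $\Gamma$ is word hyperbolic and Anosov. In particular, there is a continuous equivariant map $\xi\colon\partial\Gamma\to F_{\mu_0}$ with $\angle(\xi(x),\xi(y))=\pi$ for $x\neq y$.
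\end{fact}

Cohomology of compact spaces is \v Cech cohomology, and $P_Z(t)$ denotes the Poincar\'e polynomial of $Z$ over $\F_2$.

\begin{fact}[{see \cite[\S\,4]{DKV}}]\label{fact:cells}
The Bruhat cells $P\cdot\lambda$, for $\lambda\in W\omega$, form a CW decomposition of $F_\omega$ whose boundary maps vanish modulo~$2$. The cell $P\cdot\lambda$ has codimension $\sum_{\alpha>0,\,\alpha(\lambda)>0}m_\alpha$. Moreover, $P_{F_\omega}(t)$ divides $P_{G/P}(t)$.
\end{fact}

\subsection{Restricted root systems}

We use the classification of real simple Lie algebras by their restricted roots and multiplicities \cite[Ch.\,X]{Hel}. In types $A$, $D$, $E$ and $G_2$, all roots have the same multiplicity $a$. In type $F_4$, we call the two multiplicities $a$ and $b$. In types $B_n$, $C_n$ and $BC_n$ with $n\geq2$, we write $a$, $b_1$, $b_2$ for the multiplicities of $e_i\pm e_j$, $e_i$, $2e_i$, and we put $b=b_1+b_2$. The algebras of these three types are the following.
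\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.15}
\begin{array}{l|c||l|c}
\g&(a,b_1,b_2)&\g&(a,b_1,b_2)\\ \hline
\so(p,n),\ p>n&(1,p-n,0)&\spp(2n,\R),\ n\geq3&(1,0,1)\\
\su(p,n),\ p\geq n&(2,2p-2n,1)&\spp(2n,\C),\ n\geq3&(2,0,2)\\
\spp(p,n),\ p\geq n&(4,4p-4n,3)&\so(2n+1,\C)&(2,2,0)\\
\so^*(4n),\ n\geq3&(4,0,1)&\mathfrak e_{6(-14)},\ n=2&(6,8,1)\\
\so^*(4n+2)&(4,4,1)&\mathfrak e_{7(-25)},\ n=3&(8,0,1)
\end{array}
\end{equation}

\begin{fact}\label{fact:rankone}
Let $\beta$ be a restricted root of a reductive Lie algebra such that $\beta/2$ is not a root. The root spaces of the multiples of $\beta$ generate a simple algebra of real rank one. The pair $(m_\beta,m_{2\beta})$ is $(k,0)$, $(2k,1)$, $(4k,3)$ or $(8,7)$, and the algebra is respectively $\so(k+1,1)$, $\su(k+1,1)$, $\spp(k+1,1)$ or $\mathfrak f_{4(-20)}$.
\end{fact}

\begin{fact}[{Macdonald \cite{Mac}}]\label{fact:mac}
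Let $\g$ be simple, and put $x=t^a$ and $y=t^b$. In types $A$, $D$, $E$ and $G_2$, we have $P_{G/P}(t)=\prod_i(1-x^{d_i})/(1-x)$, where the $d_i$ are the degrees of $W$. The largest degree is the Coxeter number $h$. In types $B_n$, $C_n$ and $BC_n$,
\[
P_{G/P}(t)=\prod_{i=1}^n\frac{1-x^i}{1-x}\,(1+x^{i-1}y).
\]
In type $F_4$, the polynomial $P_{G/P}(t)$ equals
\[
(1+x)(1+x+x^2)(1+y)(1+y+y^2)(1+xy^2)(1+x^2y)\prod_{i=1}^3(1+x^iy^i).
\]
\end{fact}

\section{Fibering a flag variety}\label{s:fib}

In this section we prove Theorem~\ref{thm:main}. From now on $G/H$ has corank one, $\ab_H=\omega^\perp$, and
\[
\ell=d-1 .
\]

\subsection{A lower bound from the Lie algebra}

Call $Y\in\ab_H$ \emph{generic} if the only roots vanishing on $Y$ are those proportional to $\omega$. For such a $Y$, put
\[
\n=\bigoplus_{\alpha(Y)>0}\g_\alpha=\n^+\oplus\n^0\oplus\n^-,
\]
where the three summands correspond to the sign of $\alpha(\omega)$. Let $m_0$ be the sum of the multiplicities of the roots in $\R_{>0}\,\omega$. Since $Y$ is regular for $\h$, the Iwasawa decompositions of $\g$ and $\h$ give
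\begin{equation}\label{eq:ell}
\ell=m_0+\dim\n-\dim(\n\cap\h).
\end{equation}
We also have
\begin{equation}\label{eq:dimF}
\dim F_\omega=m_0+\dim\n^++\dim\n^- .
\end{equation}

\begin{lem}\label{lem:alg}
The vector $\omega$ lies in $\q$, and $\h\cap\n^+=\h\cap\n^-=0$. Consequently $\ell\geq m_0+\dim\n^\pm$ for both signs.
\end{lem}

\begin{proof}
The orthogonal projection of $\omega$ to $\h$ lies in $\p$ and commutes with $\ab_H$. It therefore lies in $\ab_H$, and so it is zero. Now let $X=\sum X_\alpha$ belong to $\h\cap\n^\pm$. Since $[X,\theta X]\in\h$,
\[
0=B(\omega,[X,\theta X])=B([\omega,X],\theta X)=-\sum_\alpha\alpha(\omega)\|X_\alpha\|^2 .
\]
The numbers $\alpha(\omega)$ are nonzero and all have the same sign, so $X=0$. The inequality follows from \eqref{eq:ell}.
\end{proof}

\subsection{An upper bound from the boundary}

For the rest of this section, $d\geq2$ and $\Gamma$ is as in Theorem~\ref{thm:main}. The next lemma is essentially contained in \cite{Kas,KT}. We prove it in the form that we need.

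\begin{lem}\label{lem:mu0}
For any choice of $\ab^+$, there is a vector $\mu_0\in\ab^+\smallsetminus W\ab_H$ satisfying the hypotheses of Fact~\ref{fact:anosov}. It can be chosen to vanish on every simple root whose kernel meets the component of $\mu_0$ in $\ab\smallsetminus W\ab_H$.
\end{lem}

\begin{proof}
The space $G/H$ is a vector bundle of rank at least $2$ over a compact connected base. It thus has one end, and so does $\Gamma$. By Fact~\ref{fact:sharp}, if $\gamma$ is long enough and $s$ is a generator, then $\mu(\gamma)$ and $\mu(\gamma s)$ lie in the same component of $\ab\smallsetminus W\ab_H$. Hence a single component $C$ contains $\mu(\gamma)$ for all but finitely many $\gamma$. It is an open convex cone, and $\iota C=C$.

Let $\Theta$ be the set of $\alpha\in\Delta$ whose kernel misses $C$. It is $\iota$-invariant. For $\alpha\in\Theta$, the root $\alpha$ is positive on $C$, and Fact~\ref{fact:sharp} shows that $\alpha(\mu(\gamma))$ grows linearly in $|\gamma|$. For $\alpha\in\Delta\smallsetminus\Theta$, the reflection $s_\alpha$ fixes a point of $C$ and therefore preserves $C$. Average a point of $C$ over the group generated by these reflections, obtaining $u\in C$. Then $\mu_0=u+\iota u$ lies in $C$, is positive on $\Theta$, and vanishes on $\Delta\smallsetminus\Theta$.
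\end{proof}

So $\Gamma$ is word hyperbolic, and we have a boundary map $\xi\colon\partial\Gamma\to F_{\mu_0}$.

\begin{lem}\label{lem:sphere}
Over any field $\Bbbk$, the boundary $\partial\Gamma$ has the cohomology of the sphere of dimension $\ell$.
\end{lem}

\begin{proof}
Since $G$ is connected, $\Gamma$ acts trivially on $H^*(G/H;\Bbbk)$. The Cartan--Leray spectral sequence of the compact quotient, with coefficients in $\Bbbk\Gamma$, reads
\[
H^i(\Gamma;\Bbbk\Gamma)\otimes H^j(G/H;\Bbbk)\ \Longrightarrow\ H_c^{i+j}(G/H;\Bbbk).
\]
The bundle $N$ is orientable because $K_H$ is connected. By the Thom isomorphism, the abutment vanishes below degree $d$ and is one-dimensional in degree $d$. The lowest nonzero group $H^i(\Gamma;\Bbbk\Gamma)$ survives in the spectral sequence, so it occurs for $i=d$ and is one-dimensional. The higher groups vanish because $\cd\Gamma=d$. Finally, $H^i(\Gamma;\Bbbk\Gamma)\simeq\widetilde H^{i-1}(\partial\Gamma;\Bbbk)$ by Bestvina and Mess \cite{BM}.
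\end{proof}

Consider the incidence set
\[
I=\{(\zeta,\eta)\in F_{\mu_0}\times F_\omega\mid\angle(\zeta,\eta)<\pi/2\}.
\]
On $F_{\mu_0}\times F_\omega$, the angle takes only the finitely many values $\angle(\mu_0,w\omega)$ with $w\in W$. By semicontinuity, $I$ is closed. Being $G$-invariant, it is a fiber bundle over $F_{\mu_0}$. We write $T(\zeta)\subset F_\omega$ for its fibers. The fiber $T=T(\mu_0)$ is the union of the cells $P\cdot\lambda$ with $\lambda\in W\omega$ and $\langle\lambda,\mu_0\rangle>0$. It is nonempty, because $\mu_0\notin W\ab_H$ and $w_0\mu_0=-\mu_0$. Let $I_\Gamma\to\partial\Gamma$ be the pullback of $I$ by $\xi$.

\begin{lem}\label{lem:top}
The projection $I_\Gamma\to F_\omega$ is injective, and $P_{I_\Gamma}(t)=(1+t^\ell)P_T(t)$. We have $\ell\leq\codim T$. If equality holds, then $I_\Gamma\to F_\omega$ is a homeomorphism.
\end{lem}

\begin{proof}
If $T(\xi(x))$ meets $T(\xi(y))$, the triangle inequality gives $\angle(\xi(x),\xi(y))<\pi$, so $x=y$. This proves injectivity.

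By Fact~\ref{fact:cells}, the mod~$2$ cohomology of $F_\omega$ surjects onto that of each fiber. The Leray--Hirsch theorem and Lemma~\ref{lem:sphere} then give the formula for $P_{I_\Gamma}$.

Thus $I_\Gamma$ is homeomorphic to a compact subset of $F_\omega$ with nonzero cohomology in degree $\ell+\dim T$. A compact subset of a closed connected manifold has no cohomology above the dimension of the manifold. It has none in that dimension either, unless it is the whole manifold. The last two assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix a generic $Y\in\ab_H$. Let $\ab^+$ be the chamber containing $Y+\varepsilon\omega$ for small $\varepsilon>0$, and take $\mu_0$ as in Lemma~\ref{lem:mu0}. Then $\langle\omega,\mu_0\rangle\neq0$. If $m_0>0$, then $\omega$ is a positive multiple of a positive root, so $\langle\omega,\mu_0\rangle>0$. If $m_0=0$, the chamber does not depend on the sign of $\omega$, and we choose this sign so that $\langle\omega,\mu_0\rangle>0$.

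In both cases $T$ contains the cell $P\cdot\omega$, whose codimension is $m_0+\dim\n^+$. Lemmas~\ref{lem:top} and~\ref{lem:alg} now give
\begin{equation}\label{eq:chain}
\ell\ \leq\ \codim T\ \leq\ m_0+\dim\n^+\ \leq\ \ell .
\end{equation}
So equality holds throughout, and Lemma~\ref{lem:top} identifies $F_\omega$ equivariantly with the bundle $I_\Gamma$. In particular $P_{F_\omega}(t)=(1+t^\ell)P_T(t)$. \qed

\subsection{The multiplicities of $H$}

The equalities \eqref{eq:chain} also determine the roots of $\h$. By a \emph{weight} we mean a nonzero restriction $\beta$ of a root to $\ab_H$. Let $m_\beta^+$, $m_\beta^0$ and $m_\beta^-$ be the sums of the multiplicities of the roots $\alpha$ that restrict to $\beta$ and have $\alpha(\omega)$ positive, zero and negative, respectively. We call $\beta$ \emph{balanced} if $m^+_\beta=m^-_\beta$.

\begin{prop}\label{prop:mult}
Under the hypotheses of Theorem~\ref{thm:main}, the following hold.
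\begin{enumerate}[label={\upshape(\arabic*)}]
\item For every weight $\beta$, we have $\dim\h_\beta=m^0_\beta+\min(m^+_\beta,m^-_\beta)$.
\item Any two unbalanced weights are proportional.
\item We have $\dim F_\omega+m_0\leq2\ell$, with equality if and only if all weights are balanced.
\end{enumerate}
\end{prop}

\begin{proof}
The three statements do not depend on the sign of $\omega$. Fix a generic $Y$ and choose the sign as above. By \eqref{eq:ell}, \eqref{eq:chain} and Lemma~\ref{lem:alg}, we have $\n=(\n\cap\h)\oplus\n^+$. Hence $\dim\h_\beta=m_\beta^0+m_\beta^-$ whenever $\beta(Y)>0$. Since $\h\cap\n^-=0$, this dimension is at most $m^0_\beta+m^+_\beta$. Therefore
\begin{equation}\label{eq:sign}
m_\beta^-\leq m_\beta^+\qquad\text{whenever }\beta(Y)>0 .
\end{equation}
This proves (1) for $\beta(Y)>0$, and applying $\theta$ gives the remaining weights. Summing \eqref{eq:sign} and using \eqref{eq:dimF} and \eqref{eq:chain} proves (3).

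Suppose that $\beta$ and $\beta'$ are independent and unbalanced. Replacing them by their negatives if necessary, we may assume that $m^+_\beta-m^-_\beta$ and $m^+_{\beta'}-m^-_{\beta'}$ have opposite signs. A generic $Y$ on which both weights are positive then contradicts \eqref{eq:sign}, for either sign of $\omega$. This proves (2).
\end{proof}

\section{Computations in root systems}\label{s:roots}

The purpose of this section is to prove the following.

\begin{prop}\label{prop:list}
Let $G/H$ have corank one and admit a compact quotient. Suppose that no reductive normal subgroup of real rank one acts properly and cocompactly on it. Then $G/H$ has one of the following models:
\begin{enumerate}[label={\upshape(\alph*)}]
\item $\SO_0(p,n)/\SO_0(p,n-1)$, with $p\geq n\geq2$ and $p\geq3$;
\item $\SU(p,n)/\U(p,n-1)$ or $\Sp(p,n)/\Sp(p,n-1)$, with $p\geq n\geq2$;
\item $\SO(2n,\C)/\SO(2n-1,\C)$ or $\SO^*(4n)/\SO^*(4n-2)$, with $n\geq3$;
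\item a space from rows \textup{(3)--(5)} of Theorem~\ref{thm:class};
\item $E_{6(-14)}/F_{4(-20)}$, $\SO(7,\C)/G_2(\C)$ or $G_{2(2)}/\SU(2,1)$.
\end{enumerate}
\end{prop}

\subsection{Reduction to simple groups}

If $d=1$, Lemma~\ref{lem:alg} shows that every root vanishes on $\omega$. Then $\exp(\R\omega)$ is central, and it acts properly and cocompactly by Fact~\ref{fact:proper}. We may thus assume $d\geq2$, so that Proposition~\ref{prop:mult} applies.

Write $\omega=\omega_0+\sum_{i\geq1}\omega_i$, where $\omega_0$ is central and $\omega_i$ lies in the simple ideal $\g_i$. Since $\ell=m_0+\dim\n^+$ is positive, $\omega$ is not central.

Suppose that at least two of these components are nonzero. Then restriction to $\ab_H$ is injective on the span of the roots of each $\g_i$. If two distinct roots have the same restriction, they must belong to different ideals $\g_i$ and $\g_j$. In that case $\omega=\omega_i+\omega_j$, and the two roots are proportional to $\omega_i$ and $\omega_j$. It follows that a root of $\g_i$ which is neither orthogonal nor proportional to $\omega_i$ restricts to an unbalanced weight.

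If $\omega_i\neq0$ and $\g_i$ has real rank at least two, there are two independent roots of this kind. Indeed, the roots not orthogonal to $\omega_i$ span $\ab\cap\g_i$, by irreducibility. This suffices unless $\omega_i$ is proportional to a root. If it is, take one such root and its reflection in $\omega_i^\perp$. In either case we contradict Proposition~\ref{prop:mult}(2). So every $\g_i$ with $\omega_i\neq0$ has real rank one.

If $\omega_i$ and $\omega_j$ are nonzero for distinct $i,j\geq1$, and $\omega\neq\omega_i+\omega_j$, then the roots of $\g_i$ and $\g_j$ again give independent unbalanced weights. After renumbering, we are left with $\omega=\omega_0+\omega_1$ or $\omega=\omega_1+\omega_2$. In the second case $\langle\omega_1,Y\rangle=-\langle\omega_2,Y\rangle$. In both cases $m_0=0$, and $\n^+$ is the nilradical of a minimal parabolic subalgebra of a single ideal $\g_i$ with $\omega_i\neq0$. The symmetric space of $\g_i$ then has dimension $\ell+1=d$, and the line $\ab\cap\g_i$ is not contained in $W\ab_H$. By Fact~\ref{fact:proper}, the corresponding normal subgroup acts properly and cocompactly, contrary to our assumption.

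So $\omega$ lies in a single simple ideal $\g_1$. The quantities $\ell$, $m_0$ and $F_\omega$ then involve only $\g_1$, and the weights coming from $\g_1$ give the roots of the reductive algebra $\h\cap\g_1$. The triple $(\g_1,W\omega,\ell)$ determines the model, so we may replace $\g$ by $\g_1$. If $\g_1$ has real rank one, then $\ell=m_0$, and we again obtain a normal subgroup that acts properly and cocompactly.

From now on, $\g$ is simple of real rank at least two.

\subsection{The basic inequality}

By Theorem~\ref{thm:main} and Fact~\ref{fact:cells}, a primitive root of unity of order $2\ell$ is a zero of $P_{G/P}$. Comparing with the factors in Fact~\ref{fact:mac}, and using Proposition~\ref{prop:mult}(3), we get
\begin{equation}\label{eq:basic}
\dim F_\omega+m_0\ \leq\ 2\ell\ \leq\
\begin{cases}
ah&(A,\ D,\ E,\ G_2),\\
2(n-1)a+2b&(B_n,\ C_n,\ BC_n),\\
6a+6b&(F_4).
\end{cases}
\end{equation}
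Below we describe $\omega$ up to scaling and the action of $W$.

\begin{lem}\label{lem:ranktwo}
If $\g$ has real rank two, then $\omega$ is orthogonal to a root.
\end{lem}

\begin{proof}
Otherwise $\dim F_\omega=\sum_{\alpha>0}m_\alpha$, which in rank two equals the right-hand side of \eqref{eq:basic}. So $m_0=0$ and all weights are balanced. In particular a generic $Y$ is regular in $\ab$. The highest root for the chamber of $Y$ is then the only root with its restriction to $\ab_H=\R Y$. It is not orthogonal to $\omega$, so its weight is unbalanced. This is a contradiction.
\end{proof}

\subsection{Types $A$, $D$, $E$ and $F$}

In types $E_6$, $E_7$ and $E_8$, the smallest flag varieties have dimension $16a$, $27a$ and $57a$, while $h=12$, $18$ and $30$. In type $F_4$, at least six positive roots of each length, and at least fifteen in all, are not orthogonal to $\omega$. These four types violate \eqref{eq:basic}.

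In type $A_{n-1}$ we have $h=n$. By \eqref{eq:basic} and Lemma~\ref{lem:ranktwo}, the coordinates of $\omega$ take exactly two values, with multiplicities $(1,n-1)$ or $(2,2)$. Consider the first case. Then $F_\omega$ has $n$ cells, and $P_{F_\omega}(1)$ is even by Theorem~\ref{thm:main}, so $n\geq4$. The roots not orthogonal to $\omega$ are the $\pm(e_1-e_i)$. For $n\geq4$, no vector $2e_1-e_i-e_j$ is proportional to $\omega$. So all the $e_1-e_i$ restrict to unbalanced weights, which contradicts Proposition~\ref{prop:mult}(2). The second case is $\omega=e_1$ in type $D_3=A_3$.

In type $D_n$ we have $h=2n-2$. For $n\geq4$, inequality \eqref{eq:basic} forces $\omega=e_1$, up to triality when $n=4$. For $\omega=e_1$ and any $n\geq3$, we get $\ell=(n-1)a$. By Proposition~\ref{prop:mult}(1), the algebra $\h$ has a root system of type $B_{n-1}$ with all multiplicities equal to $a$. The algebras of type $D_n$ are $\so(n,n)$, $\so(2n,\C)$ and, for $n=3$, $\mathfrak{sl}(4,\Ha)$. The last one is excluded because $(4,4,0)$ does not occur in \eqref{eq:table}. The other two give models in (a) and (c).

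\subsection{Types $B$, $C$ and $BC$}

Let $j$ be the number of nonzero coordinates of $\omega$, which we take to be positive. Then
\[
\dim F_\omega\geq jb+\Bigl(2j(n-j)+\tbinom j2\Bigr)a .
\]
For $2\leq j<n$ we have $j(n-j)\geq n-1$, so \eqref{eq:basic} fails. For $j=n\geq3$, inequality \eqref{eq:basic} forces $n=3$. It also forces the three coordinates to be equal, since otherwise two roots $e_i-e_k$ would add $2a$ to the dimension. Together with Lemma~\ref{lem:ranktwo}, this leaves three cases.

\subsubsection{The case $\omega=e_1$}
All weights are balanced, and $\ell=(n-1)a+b$. By Proposition~\ref{prop:mult}(1), the roots $e_i\pm e_k$, $e_i$ and $2e_i$ of $\h$, for $i,k\geq2$, have multiplicities $a$, $a+b_1$ and $b_2$. Let $\mathfrak s\subset\h$ be the rank-one subalgebra attached to $e_2$ by Fact~\ref{fact:rankone}. It lies in the subalgebra of $\g$ generated by the root spaces of the roots in the plane of $e_1$ and $e_2$. We go through \eqref{eq:table}.
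\begin{itemize}
\item For $\spp(2n,\R)$ and $\spp(2n,\C)$, the multiplicities of $\mathfrak s$ would be $(1,1)$ and $(2,2)$. This contradicts Fact~\ref{fact:rankone}.
\item For $\so(2n+1,\C)$, we would get $\so(5,1)\subset\so(5,\C)$. But the simple algebra $\so(6,\C)$ does not embed in $\so(5,\C)$.
\item For $\so^*(4n+2)$, we would get $\su(5,1)\subset\so^*(10)$. But $\mathfrak{sl}(6,\C)$ has no nontrivial self-dual representation of dimension $10$.
\item For $\mathfrak e_{6(-14)}$, we would get $\mathfrak s=\su(8,1)$, whose complex rank is too large.
\item For $\mathfrak e_{7(-25)}$, the algebra $\h$ would have type $BC_2$ with multiplicities $(8,8,1)$. These do not occur in \eqref{eq:table}.
\end{itemize}
The remaining algebras are $\so(p,n)$, $\su(p,n)$, $\spp(p,n)$ and $\so^*(4n)$, with $d=p$, $2p$, $4p$ and $4n-2$. They give models in (a), (b) and (c).

\subsubsection{The case $n=2$ and $\omega=e_1-e_2$}
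All weights are balanced, and $\ell=a+b$. Let $\beta$ be the common restriction of $e_1$ and $e_2$. Proposition~\ref{prop:mult}(1) gives
\[
(\dim\h_\beta,\dim\h_{2\beta})=(b_1,\,a+b_2).
\]
We compare this with Fact~\ref{fact:rankone}.
\begin{itemize}
\item For $\so(p,2)$ and $\su(p,2)$, we get $(p-2,1)$ and $(2p-4,3)$. So $p$ is even, and we obtain rows (3) and (4) of Theorem~\ref{thm:class}.
\item For $\so(5,\C)$ and $\so^*(10)$, we get $(2,2)$ and $(4,5)$, which are impossible.
\item For $\spp(p,2)$, we get $(4p-8,7)$. So $\h$ contains $\so(8,1)$ and $p=2$, or $\h$ contains $\mathfrak f_{4(-20)}$ and $p=4$. These algebras have no nontrivial complex representation of dimension $8$ and $12$, respectively.
\item For $\mathfrak e_{6(-14)}$, we get $(8,7)$. So $\h\supset\mathfrak f_{4(-20)}$ and $d=16$, which is a model in (e).
\end{itemize}

\subsubsection{The case $n=3$ and $\omega=e_1+e_2+e_3$}
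Permuting coordinates and using Proposition~\ref{prop:mult}(2), we see that all weights are balanced. The root $e_1$ shares its restriction only with $-e_2-e_3$, and $2e_1$ shares its restriction with no other root. Hence $b_1=a$ and $b_2=0$. So $\g$ is $\so(4,3)$ or $\so(7,\C)$, and $\ell=3a$. The models are $\SO_0(4,3)/G_{2(2)}$ and $\SO(7,\C)/G_2(\C)$.

\subsection{Type $G_2$}

By Lemma~\ref{lem:ranktwo}, $\omega$ is proportional to a root. All weights are then balanced, and $\ell=3a$. If $\omega$ is a long root, the positive weights are $\beta$, $2\beta$ and $3\beta$. All three are roots of $\h$ by Proposition~\ref{prop:mult}(1), which is impossible. If $\omega$ is a short root, the positive weights are $\beta$ and $2\beta$, with multiplicities $(2a,a)$ in $\h$. Since $a\in\{1,2\}$, Fact~\ref{fact:rankone} gives $a=1$. The model is $G_{2(2)}/\SU(2,1)$. This completes the proof of Proposition~\ref{prop:list}. \qed

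\section{Eliminating the remaining models}\label{s:elim}

In this section we prove Theorem~\ref{thm:class}. By Lemma~\ref{lem:model}, we may assume that $G/H$ is one of the models in Proposition~\ref{prop:list}.

\subsection{The normal sphere bundle}

\begin{fact}[{\cite[Th.\,1.3, 1.4 and 1.6--1.8]{KMT}}]\label{fact:KMT}
If $G/H$ has a compact quotient, then the sphere bundle of $N$ is fiber-homotopically trivial. In particular, for the models of Proposition~\ref{prop:list}, a compact quotient requires:
\begin{itemize}
\item $2^{\nu(n-1)}\mid p$, for $\SO_0(p,n)/\SO_0(p,n-1)$;
\item $p$ even, for $\SU(p,2)/\U(p,1)$;
\item $n=4$, for $\SO(2n,\C)/\SO(2n-1,\C)$ with $n\geq3$.
\end{itemize}
Moreover, $\SO^*(4n)/\SO^*(4n-2)$ has no compact quotient for $n\geq3$.
\end{fact}

\begin{lem}\label{lem:E6}
The space $E_{6(-14)}/F_{4(-20)}$ has no compact quotient.
\end{lem}

\begin{proof}
Here $\kk=\so(10)\oplus\so(2)$, and $\p$ is a half-spin representation $\C^{16}$. Under $K_H=\Spin(9)$, it splits into two copies of the real spin representation, one of which is $\p\cap\q$. So the pullback of $N$ to the sphere $\Spin(10)/\Spin(9)$ is the spinor bundle. Its sphere bundle is not even stably fiber-homotopically trivial, since it represents the nonzero element of $\widetilde J(\mathbf S^9)$; see \cite[\S\,8.5.1]{KMT}. Now apply Fact~\ref{fact:KMT}.
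\end{proof}

\subsection{Pontryagin classes}

The following is the result announced in \cite[\S\,7]{KMT}.

\begin{lem}\label{lem:pont}
The spaces $\SU(p,n)/\U(p,n-1)$ with $p\geq n\geq3$, and the spaces $\Sp(p,n)/\Sp(p,n-1)$ with $p\geq n\geq2$, have no compact quotients.
\end{lem}

\begin{proof}
Let $\K=\C$ or $\Ha$, and suppose that a compact quotient exists. We have $\omega=e_1$, and Lemma~\ref{lem:mu0} gives $\mu_0=e_1+\dots+e_n$ up to scaling. So $F_\omega$ is the space of isotropic lines in $\K^{p,n}$, $F_{\mu_0}$ is the space of maximal isotropic subspaces, and $T(\zeta)=\PP(\zeta)$.

The projection $\K^{p,n}\to\K^n$ presents $F_\omega$ as the sphere bundle of $\Hom_\K(\Taut,\K^p)$ over $\K\PP^{n-1}$, where $\Taut$ is the tautological line bundle. Each $T(\zeta)$ is a smooth section of this sphere bundle. Hence its normal bundle $E$ in $F_\omega$ satisfies $E\oplus\underline\R\simeq\Taut^{\oplus p}$ as real vector bundles. Moreover, by Theorem~\ref{thm:main}, each fiber sphere maps bijectively and continuously onto $\partial\Gamma$. So $\partial\Gamma$ is a topological manifold.

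It follows that $T(\xi(x))$ has an open neighborhood in $F_\omega$ that is homeomorphic to $T(\xi(x))\times\R^\ell$, by a homeomorphism which is the identity on $T(\xi(x))$. Rational Pontryagin classes are topological invariants \cite{Nov,KS}. Thus $p_1(E)=0$, and hence $p_1(\Taut)=0$, in rational cohomology. But $p_1(\Taut)$ equals $c_1^2$ for $\K=\C$ and $-2c_2$ for $\K=\Ha$. These classes are nonzero in the stated ranges.
\end{proof}

\subsection{Two spaces related to $G_2$}

\begin{lem}\label{lem:SO7}
The space $\SO(7,\C)/G_2(\C)$ has no compact quotient.
\end{lem}

\begin{proof}
Suppose that it has one. Here $\ell=6$, and $F_\omega$ has real dimension $12$. The set $W\ab_H$ cuts the chamber $x_1\geq x_2\geq x_3\geq0$ along the plane $x_1=x_2+x_3$. The side $x_1<x_2+x_3$ meets all three walls, and the other side meets the walls $x_2=x_3$ and $x_3=0$. By Lemma~\ref{lem:mu0}, $\mu_0$ is a multiple of $e_1$. So $F_{\mu_0}$ is the quadric of complex dimension~$5$.

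The rational cohomology of this quadric is generated in degree $2$. By Lemma~\ref{lem:sphere}, $\xi^*$ therefore vanishes in all positive degrees.

All Bruhat cells have even dimension, so $H^*(F_\omega;\Q)\to H^*(T;\Q)$ is onto, and the Leray--Hirsch theorem applies over $\Q$ to $I\to F_{\mu_0}$. Pull back a nonzero class of $H^{12}(F_\omega;\Q)$ to $I$. Since $\dim T=6$, the result lies in the ideal generated by the classes of positive degree on $F_{\mu_0}$. It thus vanishes on $I_\Gamma$. This is absurd, because $I_\Gamma\to F_\omega$ is a homeomorphism.
\end{proof}

For the last space we use the following combination of results of Danciger, Gu\'eritaud and Kassel \cite{DGK} and of Seppi, Smith and Toulisse \cite{SST}.

\begin{fact}\label{fact:spacelike}
Let $p>n\geq1$, and let $\Gamma\subset\SO_0(p,n)$ be torsion-free and Anosov with respect to the stabilizer of an isotropic line. Suppose that $\partial\Gamma$ is connected and $\cd\Gamma=p$. Then $\Gamma$ acts properly and cocompactly on a smooth spacelike submanifold of $\Hyp^{p,n-1}_\R$ of dimension $p$ without boundary.
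\end{fact}

\begin{lem}\label{lem:G2}
The space $G_{2(2)}/\SU(2,1)$ has no compact quotient.
\end{lem}

\begin{proof}
Suppose that a torsion-free group $\Gamma$ gives one. Then $\cd\Gamma=4$, and $\partial\Gamma$ is connected by Lemma~\ref{lem:sphere}. Under the inclusion $G_{2(2)}\subset\SO_0(4,3)$, the Weyl chamber of $G_{2(2)}$ is the part of the chamber $x_1\geq x_2\geq x_3\geq0$ where $x_1=x_2+x_3$. The Cartan projection of $\SU(2,1)$ is its wall $x_1=x_2$. By Facts~\ref{fact:sharp} and~\ref{fact:anosov}, $\Gamma$ satisfies the hypotheses of Fact~\ref{fact:spacelike}. Let $M\subset\Hyp^{4,2}_\R$ be the resulting submanifold.

View $\R^{4,3}$ as the space of imaginary split octonions, and let $Q$ be the negative of its bilinear form. The cross product $u\times v$ is orthogonal to $u$ and $v$, and
\[
Q(u\times v,u\times v)=Q(u,u)Q(v,v)-Q(u,v)^2 .
\]
The group $G_{2(2)}$ preserves the $3$-form $\varphi(u,v,w)=Q(u\times v,w)$ and its Hodge dual $\psi$.

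We claim that $\psi$ is nonzero on every spacelike $4$-plane. Let $u,v,w$ be a $Q$-orthonormal basis of the orthogonal complement of such a plane. Then $u\times v$ and $w$ are $Q$-unit vectors in $\{u,v\}^\perp$, where $Q$ has signature $(1,4)$. The reverse Cauchy--Schwarz inequality gives $|\varphi(u,v,w)|\geq1$, and the claim follows.

Let $R$ be the radial vector field on $\R^{4,3}$. Then $d(i_R\psi)=4\psi$. Both $\psi$ and $i_R\psi$ are invariant under $G_{2(2)}$ and under $-\mathrm{id}$, so they define invariant forms on $\Hyp^{4,2}_\R$. Hence $\psi$ induces an exact volume form on the closed manifold $\Gamma\backslash M$. This contradicts Stokes' theorem.
\end{proof}

The use of an exact invariant volume form is in the spirit of Benoist and Labourie \cite{BL}.

\subsection{Proof of Theorem~\ref{thm:class}}

We go through Proposition~\ref{prop:list}. By Fact~\ref{fact:KMT}, case (a) gives row (1) and case (c) gives row (6). By Lemma~\ref{lem:pont} and Fact~\ref{fact:KMT}, case (b) gives row (2). Case (d) consists of rows (3)--(5). Case (e) is excluded by Lemmas~\ref{lem:E6}, \ref{lem:SO7} and~\ref{lem:G2}. \qed

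\section{Local geometric fibrations}\label{s:local}

By \cite[Prop.\,9.3]{KMT}, $G/H$ has local geometric fibrations if and only if some linear subspace $V\subset\p$ satisfies $\Ad_k(V)\oplus(\p\cap\h)=\p$ for all $k\in K$. An equivalent condition is:
\begin{equation}\label{eq:V}
\dim V=d\quad\text{and}\quad V\cap\Ad_K(\ab_H)=\{0\}.
\end{equation}
A subspace satisfying \eqref{eq:V} for a model of $G/H$ also satisfies it for $G/H$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
(1) Suppose first that a reductive subgroup $L$ acts properly and cocompactly. After conjugation it is $\theta$-stable, and $V=\p\cap\mathfrak l$ satisfies \eqref{eq:V} by Fact~\ref{fact:proper}. By Theorem~\ref{thm:class}, the only other possibility is a model in row (1). There $2^{\nu(q)}$ divides $p$, and Kobayashi and Yoshino construct $V$ under this Hurwitz--Radon condition \cite[Th.\,1.1.6]{KY}. Finally, a fiber of a smooth fibration has trivial normal bundle, so $N$ is trivial.

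(2) Take $V=\p\cap\q\simeq\C^2$. The group $K_H=\U(2)$ is transitive on the unit sphere of $V$, and $\omega\in V$ by Lemma~\ref{lem:alg}. So every nonzero vector of $V$ is conjugate to a multiple of the short root $\omega$. On the other hand, $\ab_H$ is spanned by a long root. Hence \eqref{eq:V} holds. There is no compact quotient by Lemma~\ref{lem:G2}.
\end{proof}

\begin{thebibliography}{KLP18b}

\bibitem[Ben96]{Ben} Y. Benoist, \emph{Actions propres sur les espaces homog\`enes r\'eductifs}, Ann. of Math. 144 (1996).

\bibitem[BL92]{BL} Y. Benoist, F. Labourie, \emph{Sur les espaces homog\`enes mod\`eles de vari\'et\'es compactes}, Publ. Math. IH\'ES 76 (1992).

\bibitem[BM91]{BM} M. Bestvina, G. Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991).

\bibitem[CT20]{CT} R. Canary, K. Tsouvkas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).

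\bibitem[DGK24]{DGK} J. Danciger, F. Gu\'eritaud, F. Kassel, \emph{Convex cocompact actions in real projective geometry}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[DR24]{DR} C. Davalo, J. M. Riestenberg, \emph{Finite-sided Dirichlet domains and Anosov subgroups}, preprint, 2024.

\bibitem[DKV83]{DKV} J. J. Duistermaat, J. A. C. Kolk, V. S. Varadarajan, \emph{Functions, flows and oscillatory integrals on flag manifolds and conjugacy classes in real semisimple Lie groups}, Compositio Math. 49 (1983).

\bibitem[DS20]{DS} D. Dumas, A. Sanders, \emph{Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations}, Geom. Topol. 24 (2020).

\bibitem[GW12]{GW} O. Guichard, A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem[Hel78]{Hel} S. Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, 1978.

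\bibitem[KLP18a]{KLPa} M. Kapovich, B. Leeb, J. Porti, \emph{Dynamics on flag manifolds: domains of proper discontinuity and cocompactness}, Geom. Topol. 22 (2018).

\bibitem[KLP18b]{KLPb} M. Kapovich, B. Leeb, J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem[Kas08]{Kas} F. Kassel, \emph{Proper actions on corank-one reductive homogeneous spaces}, J. Lie Theory 18 (2008).

\bibitem[KMT26]{KMT} F. Kassel, Y. Morita, N. Tholozan, \emph{Compact quotients of homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.

\bibitem[KT24]{KT} F. Kassel, N. Tholozan, \emph{Sharpness of proper and cocompact actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem[KS77]{KS} R. Kirby, L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

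\bibitem[Kob89]{Kob89} T. Kobayashi, \emph{Proper action on a homogeneous space of reductive type}, Math. Ann. 285 (1989).

\bibitem[Kob96]{Kob96} T. Kobayashi, \emph{Criterion for proper actions on homogeneous spaces of reductive groups}, J. Lie Theory 6 (1996).

\bibitem[KY05]{KY} T. Kobayashi, T. Yoshino, \emph{Compact Clifford--Klein forms of symmetric spaces---revisited}, Pure Appl. Math. Q. 1 (2005).

\bibitem[Li26]{Li} K. Li, \emph{A topological obstruction for Anosov representations into $\mathrm{PO}(p,q)$}, arXiv:2610.20197.

\bibitem[Mac72]{Mac} I. G. Macdonald, \emph{The Poincar\'e series of a Coxeter group}, Math. Ann. 199 (1972).

\bibitem[Nov65]{Nov} S. P. Novikov, \emph{Topological invariance of rational Pontrjagin classes}, Dokl. Akad. Nauk SSSR 163 (1965).

\bibitem[SST23]{SST} A. Seppi, G. Smith, J. Toulisse, \emph{On complete maximal submanifolds in pseudo-hyperbolic space}, preprint, 2023.

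\end{thebibliography}

\end{document}
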